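\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
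\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Serrin's problem along balanced networks]
{Solutions to Serrin's overdetermined problem along balanced networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct unbounded domains $\Omega\subset\R^N$, $N\ge3$, in which the overdetermined problem
$$
-\Delta u=f(u),\ u>0\quad\text{in }\Omega,\qquad u=0,\quad\de_\nu u=\mathrm{const}\quad\text{on }\de\Omega
$$
is solvable. The admissible nonlinearities include $f\equiv1$ and $f(u)=\lambda u$. Every finite or periodic network of segments and rays which carries tensions in equilibrium, and whose angles exceed $\pi/3$, is a limit of rescaled domains of this kind. The domains consist of balls joined by thin necks, and their ends along the rays converge exponentially to periodic domains of revolution. In particular, there are examples with any number $k\ge3$ of such ends and, if $k\ge4$, with any number of handles. This is the counterpart of Kapouleas' theorem on constant mean curvature surfaces, and it confirms a prediction of Ros and Sicbaldi.
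\end{abstract}

\maketitle

\section{Introduction and main result}

Serrin's theorem \cite{Se} of 1971 states that the overdetermined problem
\begin{equation}\label{eq:main}
-\Delta u=f(u),\quad u>0\quad\text{in }\Omega,\qquad\quad u=0,\quad \de_\nu u=-c\quad\text{on }\de\Omega
\end{equation}
can be solved in a bounded $C^2$ domain $\Omega\subset\R^N$ only if $\Omega$ is a ball. Here $c>0$ is a constant and $\nu$ is the outer unit normal. The basic case is the torsion equation $f\equiv1$, for which one speaks of \emph{Serrin domains}. A second classical case is $f(u)=\lambda u$, which describes extremal domains for the first Dirichlet eigenvalue. We ask which shapes become possible when $\Omega$ is unbounded.

The guide to this question is the theory of hypersurfaces of constant mean curvature. There, Alexandrov's theorem \cite{Al} plays the role of Serrin's, and Delaunay's unduloids are the first nontrivial noncompact examples. Korevaar, Kusner and Solomon \cite{KKS} proved that the ends of properly embedded surfaces of finite topology in $\R^3$ are asymptotic to Delaunay surfaces. Kapouleas \cite{Ka} showed that surfaces with such ends exist in abundance. He joined spheres by small necks along a graph whose edges carry forces in equilibrium. We refer to \cite{MP} for another construction and to \cite{BK} for higher dimensions.

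For \eqref{eq:main}, Berestycki, Caffarelli and Nirenberg \cite{BCN} conjectured that balls, half-spaces, generalized cylinders and their complements are the only examples with connected complement and bounded solution. Sicbaldi \cite{Si} disproved this for $f(u)=\lambda u$ by bifurcation from a cylinder, see also \cite{SS}. Fall, Minlend and Weth \cite{FMW} obtained periodic Serrin domains close to $B^n\times\R^m$, and Ruiz, Sicbaldi and Wu \cite{RSW} treated general nonlinearities near a cylinder. For monostable $f$, del Pino, Pacard and Wei \cite{DPW} found domains bounded by perturbations of large dilations of minimal or constant mean curvature hypersurfaces. Their domains contain large balls, which is impossible for $f\equiv1$ or $f(u)=\lambda u$ with $c$ and $\lambda$ fixed.

In the plane more is known. D\'avila, del Pino, Musso and Wheeler \cite{DDMW} built periodic Serrin bands from a straight chain of discs, using the solution of \cite{HHP} as a neck. Cerezo, Fern\'andez and Mira \cite{CFM} found a family of bands joining the strip to such a chain, and Hauswirth and Mira \cite{HM} proved that there are no other bands. For $N\ge3$, as far as we know, all unbounded Serrin domains in the literature are generalized cylinders, small perturbations of them, or products of planar examples with a Euclidean space. Ros and Sicbaldi \cite{RS} predicted that the true picture is much richer, and that there are domains of nontrivial finite topology whose ends are asymptotic to domains of Delaunay type.

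In this paper we prove this prediction in all dimensions $N\ge3$. Our only assumption on the equation is the existence of a nondegenerate solution in a ball.
\begin{itemize}
\item[(H)] $f\in C^\infty([0,\infty))$, and \eqref{eq:main} has a radial solution $\omega=\omega(|x|)$ in a ball of radius $R$, with $\omega'<0$ on $(0,R]$. The radial solution $v_0$ of $-\Delta v_0=f'(\omega)v_0$ with $v_0(0)=1$ satisfies $v_0'(R)\omega'(R)\ne v_0(R)\omega''(R)$.
\end{itemize}
The last inequality says that the Neumann value of the radial solutions has nonzero derivative with respect to their value at the center. Condition (H) holds for every $c>0$ if $f\equiv1$, since then $v_0\equiv1$. It also holds for every $c>0$ if $f(u)=\lambda u$ with $\lambda>0$, since then $v_0$ is a multiple of $\omega$. By the implicit function theorem it persists under small changes of $f$. After a rescaling, it therefore holds for all small $c$ whenever $f(0)>0$ or $f(0)=0<f'(0)$.

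Let $\Lambda$ be a discrete group of translations of $\R^N$, possibly trivial. A \emph{network with periods $\Lambda$} is a connected $\Lambda$-invariant graph $\Gamma\subset\R^N$ whose edges are segments and rays, meet only at common endpoints, and are finite in number modulo $\Lambda$. It is \emph{balanced} if its edges carry $\Lambda$-invariant weights $\mu_E>0$ with
\begin{equation}\label{eq:balance}
\sum_{E\ni P}\mu_E\,e_{P,E}=0\qquad\text{at every vertex }P,
\end{equation}
where $e_{P,E}$ is the unit vector pointing from $P$ along $E$. A balanced network is \emph{admissible} if any two edges at a vertex form an angle larger than $\pi/3$, and the distance between disjoint edges is bounded below. The latter is automatic if $\Lambda$ is trivial or if there are no rays.

By a \emph{Delaunay domain} we mean a domain $\cD$ with a bounded solution $u_\cD$ of \eqref{eq:main} which lies at bounded distance from a line, and which is invariant under the rotations about this line and under a translation along it. An end of $\Omega$ is \emph{exponentially asymptotic} to $\cD$ if there is a diffeomorphism $\Psi$ from an end of $\ov\cD$ onto the corresponding end of $\ov\Omega$ such that $\Psi-\id$ and $u\circ\Psi-u_\cD$ decay exponentially in $C^2$.

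\begin{Theorem}\label{thm:main}
Let $N\ge3$ and assume {\rm(H)}. There are Delaunay domains $\cD_\tau$, $0<\tau<\tau_0$, converging to a chain of tangent balls of radius $R$ as $\tau\to0$, with the following property. Let $\Gamma$ be an admissible network with periods $\Lambda$. Then, for every sufficiently large $L$, problem \eqref{eq:main} has a bounded solution $u$ in a smooth domain $\Omega_L\subset\R^N$ such that:
\begin{itemize}
\item[(i)] $\Omega_L$ and $u$ are invariant under $L\Lambda$, and the Hausdorff distance between $L^{-1}\Omega_L$ and $\Gamma$ is $O(L^{-1/8})$.
\item[(ii)] $\Omega_L$ consists of almost round balls of radius $R$, one for each vertex of a subdivision of $\Gamma$, joined by one thin neck for each edge. In particular, it has the homotopy type and the ends of $\Gamma$, and $\de\Omega_L$ and $\R^N\setminus\ov{\Omega_L}$ are connected.
\item[(iii)] The end of $\Omega_L$ along a ray $E$ is exponentially asymptotic to a copy of $\cD_\tau$ with axis parallel to $E$, where $\tau=L^{-1/2}\mu_E^{1/(N-1)}$.
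\end{itemize}
\end{Theorem}

No symmetry, flexibility or nondegeneracy of $\Gamma$ is required. The angle condition keeps the neighbours of a ball from overlapping. We have the following corollary.

\begin{Corollary}\label{cor:top}
Let $N\ge3$ and assume {\rm(H)}.
\begin{itemize}
\item[(i)] Let $k\ge4$ and $g\ge0$, or $k=3$ and $g=0$. Then \eqref{eq:main} has a bounded solution in a domain which is homotopy equivalent to a wedge of $g$ circles and has exactly $k$ ends, each exponentially asymptotic to a Delaunay domain. For $N=3$ its boundary is a connected surface of genus $g$ with $k$ punctures.
\item[(ii)] Let $\Lambda$ have rank at least two. For all large $L$, problem \eqref{eq:main} has a bounded solution in an $L\Lambda$-periodic domain with compact quotient, one end and infinitely generated fundamental group.
\end{itemize}
\end{Corollary}

The domain $\cD_\tau$ has a nonzero flux along its axis, and the fluxes of the ends of a domain of finite topology add up to zero, see Lemma~\ref{lem:flux}. Hence a single end of this type is impossible. Two such ends must be parallel, and then the domain is rotationally symmetric and $g=0$ by \cite{RS}. So the only case left undecided by Corollary~\ref{cor:top}(i) is $k=3$, $g\ge1$.

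The plan of joining balls along a balanced graph is that of Kapouleas \cite{Ka}, and the closest earlier result for \eqref{eq:main} is the planar chain of \cite{DDMW}. Our neck is the solution of the one-phase Bernoulli problem found by Liu, Wang and Wei \cite{LWW}. We rely on its asymptotics \cite{FFS} and on its nondegeneracy, which was recently proved by Liu, Wang, Wei and Yang \cite{LWWY}. As in \cite{MP}, we enlarge the function spaces by geometric motions. The flux is the analogue of the one in \cite{KKS}, and it is used for Serrin bands in \cite{HM}.

We prescribe the flux through every neck instead of the positions of the balls. The obstructions at the balls then vanish by a conservation law, and the remaining problem is solved by a local iteration, uniformly for all graphs. Locality also yields the Delaunay asymptotics. The positions of the balls are determined only at the end. This last step is a perturbation of a convex problem, because the gap between two balls grows with the flux through their neck.

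In Section~\ref{sec:model} we transfer the problem to a model manifold and estimate its linearization. Section~\ref{sec:linear} provides an approximate right inverse. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Corollary~\ref{cor:top} in Section~\ref{sec:top}.

\section{The problem on a model manifold and its linearization}\label{sec:model}

Replacing $u$, $f$ and $\Gamma$ by $u(R\,\cdot)/(cR)$, $Rf(cR\,\cdot)/c$ and $R^{-1}\Gamma$, we may assume that $R=c=1$. We extend $f$ smoothly to $\R$, and $\omega$ as a radial solution slightly beyond $|x|=1$. Let $B$ be the unit ball and $\langle y\rangle=(1+|y|^2)^{1/2}$. We fix $\alpha\in(0,1)$ and
$$
\gamma:=N-\tfrac{11}{4}\in(0,N-2).
$$

A \emph{pair} $(X,u)$ on an $N$-manifold $M$ with boundary consists of a $C^2$ immersion $X:M\to\R^N$ and a $C^2$ function $u$ vanishing on $\de M$. We write $\nabla_X$ and $\Delta_X$ for the Euclidean gradient and Laplacian in the local coordinates $X$, and we put
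$$
\cP(X,u)=(\cP_1,\cP_2):=\Bigl(\Delta_Xu+f(u),\ \tfrac12\bigl(|\nabla_Xu|^2-1\bigr)\big|_{\de M}\Bigr).
$$
The \emph{flux} through a compact hypersurface $S$ with $\de S\subset\de M$ and unit normal $\mathbf n$ is
$$
\Phi(S):=\int_ST\mathbf n\in\R^N,\qquad T:=\Bigl(\frac{1+|\nabla_Xu|^2}2-\int_0^uf\Bigr)I-\nabla_Xu\otimes\nabla_Xu .
$$
Normals and measures are those induced by $X$. Both $\cP$ and $\Phi$ are unchanged if a constant is added to $X$. They therefore make sense when $X$ is only defined locally up to translations. We write $\cP^0$ and $\Phi^0$ for the same objects with $f=0$.

\begin{Lemma}\label{lem:flux}
{\rm(i)} Let $O\subset M$ be a compact region bounded by a part of $\de M$ and by outward oriented hypersurfaces $S_1,\dots,S_n$. Then
\begin{equation}\label{eq:flux}
\sum_l\Phi(S_l)=-\int_O\cP_1\,\nabla_Xu+\int_{O\cap\de M}\cP_2\,\nu .
\end{equation}
{\rm(ii)} Let $u$ be a smooth solution of \eqref{eq:main}, and let $(Y,v)$ be a variation of the pair $(\id,u)$, with $v=0$ on the boundary. Put $w=v-Y\cdot\nabla u$. Then
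$$
D\cP(\id,u)[Y,v]=\cJ_uw:=\bigl(\Delta w+f'(u)w,\ -\de_\nu w-u_{\nu\nu}w\bigr),
$$
and the variation of $\Phi(S)$ depends only on $w$. A given $w$ is obtained from the variation
$$
\iota_uw:=\bigl(-w\nabla u,\ (1-|\nabla u|^2)w\bigr).
$$
\end{Lemma}

\begin{proof}
We have $\operatorname{div}T=-\cP_1\nabla_Xu$ in $M$ and $T\nu=-\cP_2\nu$ on $\de M$, which gives (i).

In (ii), $w$ is the variation of $u\circ X^{-1}$. This gives the first component of $\cJ_u$. The second one is $\nabla u\cdot\nabla w+Y\cdot D^2u\nabla u$. On the boundary we have $\nabla u=-\nu$, $D^2u\,\nu=u_{\nu\nu}\nu$ and $Y\cdot\nu=w$, so it has the stated form. If $w=0$, then $Y$ is tangent to the boundary and $(Y,v)$ is an infinitesimal reparametrization. Such a variation only moves $S$, and this does not change the flux by (i). The last claim is immediate.
\end{proof}

The next proposition collects what we use about the neck. We write $y=(y',y_N)$.

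\begin{Proposition}[\cite{LWW,FFS,LWWY}]\label{prop:neck}
Let $N\ge3$. There are a smooth domain $\cC\subset\R^N$ and $U\in C^\infty(\ov\cC)$, positive and harmonic in $\cC$, with $U=0$ and $|\nabla U|=1$ on $\de\cC$, such that:
\begin{itemize}
\item[(i)] $U$ depends only on $|y'|$ and $|y_N|$, and $\R^N\setminus\cC=\{|y'|\ge r_0,\ |y_N|\le\varphi(|y'|)\}$. Here $r_0>0$, and $\varphi$ increases strictly from $\varphi(r_0)=0$ to a finite limit $b>0$.
\item[(ii)] The function $h:=|y_N|-b-U$ satisfies $|\nabla^jh|\le C_j|y|^{2-N-j}$ for large $|y|$ and all $j\ge0$.
\item[(iii)] If $w\in C^\infty(\ov\cC)$ solves $\cJ_Uw=0$ (with $f=0$), tends to zero at infinity and has $\nabla w\in L^2(\cC)$, then $w$ is a linear combination of $\de_1U,\dots,\de_{N-1}U$.
\end{itemize}
\end{Proposition}

The solution is constructed in \cite[Theorem 1]{LWW}. The limit $b$ and the estimates (ii) for $j\le2$ are in \cite[Remarks 1.4, 1.5]{FFS} and \cite[(2.7), Proposition 2.5]{LWWY}. Part (iii) is \cite[Theorem 1.1(ii)]{LWWY}. To obtain (ii) for $j>2$, use $(y',s)$ with $s=U$ as coordinates on an end. Then $h$ solves an elliptic equation $a^{kl}(\nabla h)\de_{kl}h=0$ with the oblique condition $2h_s+h_s^2=|\nabla_{y'}h|^2$ on $\{s=0\}$, and the scaled elliptic estimates apply.

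The \emph{waist} $S=\ov\cC\cap\{y_N=0\}$ is a disc on which $\de_NU=0$. If it is oriented by $e_N$, then
\begin{equation}\label{eq:kappa}
\Phi^0(S)=\kappa e_N,\qquad\kappa:=\frac12\int_S(1+|\nabla U|^2)>0 .
\end{equation}

We now describe the data of the construction. Let $C_0\ge1$ be fixed and let $\e$ be small. A \emph{loaded graph} is a connected simple graph $\cG$ in which every oriented edge $a=(i,j)$, with reverse $\bar a=(j,i)$, carries a unit vector $e_a=-e_{\bar a}$ and a number $\e_a=\e_{\bar a}$, such that
\begin{itemize}
\item[(G1)] $\e/C_0\le\e_a\le C_0\e$;
\item[(G2)] $|e_a-e_{a'}|\ge1$ for distinct edges $a,a'$ leaving the same vertex;
\item[(G3)] $\sum_a\e_a^{N-1}e_a=0$, the sum being over the edges leaving any given vertex.
\end{itemize}
The graph may be infinite. Its degrees are bounded by (G2). Until the end of Lemma~\ref{lem:embed}, all constants may depend on $N$, $f$, $\omega$ and $C_0$, but not on $\e$ or $\cG$.

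Fix a large $K$ and a small $r_1>0$. For each edge rotate $(\cC,U,h)$ so that its axis becomes $\R e_a$, keeping the same notation, and put
$$
\cN_a=\cN_{\bar a}:=\{y\in\ov\cC:\ \e_a|y|<4r_1\},\qquad\cE_a:=\{y\in\cN_a:\ |y|>K,\ y\cdot e_a<0\}.
$$
For each vertex $i$ take a copy of $\ov B$, with coordinate $x$. If $a$ leaves $i$, we identify $\cE_a$ with a subset of this copy by
\begin{equation}\label{eq:glue}
x=\Theta_a\bigl(\e_ay^\perp,\e_aU(y)\bigr),\qquad\Theta_a(z,s):=(1-s)\bigl(z+\sqrt{1-|z|^2}\,e_a\bigr),
\end{equation}
where $y^\perp$ is the component of $y$ orthogonal to $e_a$. By Proposition~\ref{prop:neck}(ii), this is a diffeomorphism onto a half-annular region around $e_a$. It maps $\de\cC$ into $\de B$, and $\frac12\e_a|y|\le|x-e_a|\le2\e_a|y|$. By (G2), these regions are disjoint. We discard the small part of $\ov B$ which each of them encloses.

The result of all these identifications is a smooth manifold $M$ with boundary. The waists $S_a\subset\cN_a$, oriented by $e_a$, cut $M$ into compact pieces $M_i$, one for each vertex, and each $M_i$ is a topological ball. Since $|x|=1-\e_aU$ on $\cE_a$, the formulas
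$$
u_0:=\omega(|x|)\quad\text{on the balls},\qquad u_0:=\omega(1-\e_aU)\quad\text{on }\cN_a
$$
define a smooth function on $M$, which is positive in the interior and zero on $\de M$.

Next we define approximate immersions. They depend on one parameter $\zeta_a=(\theta_a,t_a)\in e_a^\perp\times\R$ for each oriented edge. Put
$$
A_az:=(z\cdot e_a)\theta_a-(z\cdot\theta_a)e_a,\qquad q_a:=\bigl(1+\e_a(b+t_a)\bigr)e^{A_a}e_a,\qquad Z_a(y):=A_ay-t_ae_a .
$$
Thus $A_a$ is skew, $A_ae_a=\theta_a$, and $Z_a$ is a Killing field. Fix a smooth $\eta:\R\to[0,1]$ with $\eta=0$ on $(-\infty,2]$ and $\eta=1$ on $[3,\infty)$. On $\cE_a$ let $\psi_a:=\eta(|y|/K)$ and $\chi_a:=1-\eta(\e_a|y|/r_1)$, and let $\psi_a:=0$ on the rest of $\cN_a$. For $a$ leaving $i$ we set
\begin{equation}\label{eq:Xzeta}
X^i_\zeta:=(1-\psi_a)(q_a+\e_ay)+\psi_a\,e^{\chi_aA_a}\Bigl(x-\chi_a\e_ah(y)\frac x{|x|}\Bigr)\qquad\text{on }M_i\cap\cN_a ,
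\end{equation}
and $X^i_\zeta:=x$ on the rest of $M_i$. Near the waist of $a=(i,j)$ we have $X^i_\zeta=q_a+\e_ay$ and $X^j_\zeta=q_{\bar a}+\e_ay$. These maps differ by the constant
\begin{equation}\label{eq:da}
d_a:=q_a-q_{\bar a}.
\end{equation}
So the $X^i_\zeta$ define a smooth map $X_\zeta$ on $M$, locally up to translations. The vector $d_a$ will join the center of the ball $i$ to that of the ball $j$.

Let $\rho:=\e_a\langle y\rangle$ on $\cN_a$ and $\rho:=r_1$ elsewhere. The \emph{scaled chart} at $P\in M$ is the coordinate $\e_a(y-y(P))/\rho(P)$ if $P\in\cN_a$ and $\e_a|y(P)|\le3r_1$, and $(x-x(P))/\rho(P)$ otherwise. We restrict it to the component containing $P$ of the set where its modulus is below a small fixed constant. These charts have uniformly smooth boundaries and transition maps. We put
$$
\|w\|_{j,\beta}:=\sup_P\rho(P)^\beta\,\|w\|_{C^{j,\alpha}(\text{scaled chart at }P)},\qquad
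\|\sigma\|_*:=\|\sigma_1\|_{0,\gamma+2}+\|\sigma_2\|_{1,\gamma+1},
$$
where $\sigma=(\sigma_1,\sigma_2)$ consists of a function on $M$ and a function on $\de M$.

Let $\cX$ be the Banach space of all $(Y,v,\zeta,\lambda)$, where $Y:M\to\R^N$, $v:M\to\R$ with $v|_{\de M}=0$, and $\lambda_i\in\R^N$ for each vertex, with the norm
$$
\e^{-1-\gamma}\Bigl(\|Y\|_{2,\gamma}+\|v\|_{2,\gamma}+\sup_i|\lambda_i|\Bigr)+\sup_a|\zeta_a| .
$$
Let $\cY$ be the Banach space of all $(\sigma,\phi)$, where $\phi_a=-\phi_{\bar a}\in\R^N$, with the norm
$$
\e^{-1-\gamma}\|\sigma\|_*+\e^{1-N}\sup_a|\phi_a| .
$$
Fix a vector field $\bm(x)=m(|x|)x$, where $m\ge0$ is smooth, nonzero and supported in $\{|x|<1/4\}$. We write $\lambda\cdot\bm$ for the function which equals $\lambda_i\cdot\bm(x)$ on the ball $i$. We will solve $\cF=0$, where
$$
\cF(Y,v,\zeta,\lambda):=\Bigl(\cP(X_\zeta+Y,u_0+v)-(\lambda\cdot\bm,0),\ \bigl(\Phi(S_a)-\kappa\e_a^{N-1}e_a\bigr)_a\Bigr)
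$$
and the fluxes are those of the pair $(X_\zeta+Y,u_0+v)$.

\begin{Proposition}\label{prop:F}
There is $\delta_0>0$ such that the following holds for small $\e$.
\begin{itemize}
\item[(i)] $\cF$ is a $C^2$ map from the ball of radius $\delta_0$ in $\cX$ to $\cY$, with $\|D^2\cF\|\le C$ and $\|\cF(0)\|\le C\e^{3/4}$.
\item[(ii)] Let $\cL_a$ be the linearization of $(\cP^0,\Phi^0(S_a))$ at the pair $(\e_ay,\e_aU)$. Up to errors of operator norm $O(\e^{1/5})$, the derivative $D\cF(0)$ acts
\begin{itemize}
\item[(a)] as $(D\cP(\id,\omega),0)$ on variations $(Y,v)$ which vanish on all the sets $\{\rho\le\e_a^{4/5}\}\subset\cN_a$;
\item[(b)] as $\cL_a$ on variations $(Y,v)$ supported in $\{\rho\le\e_a^{1/5}\}\subset\cN_a$;
\item[(c)] as $\zeta_a\mapsto\cL_a[\e_a\psi_aZ_a,0]$ on the parameters.
\end{itemize}
\end{itemize}
\end{Proposition}

\begin{proof}
In the scaled chart at $P$ put $r=\rho(P)$, $\tilde X=(X-X(P))/r$ and $\tilde u=u/r$. Then
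\begin{equation}\label{eq:scaled}
(r\cP_1,\cP_2)=\Bigl(\Delta_{\tilde X}\tilde u+rf(r\tilde u),\ \tfrac12(|\nabla_{\tilde X}\tilde u|^2-1)\Bigr).
\end{equation}
This is a smooth function of $(\tilde X,\tilde u)\in C^{2,\alpha}$ with values in $C^{0,\alpha}\times C^{1,\alpha}$, uniformly in $r$. Likewise, $\e_a^{1-N}\Phi(S_a)$ is a smooth function of $(X,u)/\e_a$ near $S_a$, and it differs from its version with $f=0$ by $O(\e)$.

Below, $O(\cdot)$ includes all derivatives in the scaled charts and in $\zeta$. On the part of $\cE_a$ where $\chi_a=1$, we have $U+h=-y\cdot e_a-b$, and so
\begin{equation}\label{eq:expand}
x-\e_ah\frac x{|x|}=\Theta_a\bigl(\e_ay^\perp,-\e_a(y\cdot e_a+b)\bigr)=(1+\e_ab)e_a+\e_ay+O(\rho^2).
\end{equation}
Moreover, $u_0=\e_aU+O(\rho^2)$ on $\cN_a$. Together with \eqref{eq:Xzeta}, this shows that for $|\zeta|\le\delta_0$ the scaled pairs $(\tilde X_\zeta,\tilde u_0)$ are $O(1)$ and that the $\tilde X_\zeta$ are uniformly immersions.

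An increment $(Y,v)$ of norm one changes $(\tilde X,\tilde u)$ by at most $C(\e/r)^{1+\gamma}$ in $C^{2,\alpha}$. This quantity is bounded, and it is also the size of $(r\sigma_1,\sigma_2)$ allowed by the norm of $\cY$. Hence every derivative of $\cF$ which involves at least one differentiation in $(Y,v)$ is bounded. By the mean value theorem, it remains for (i) to study $\cF$ at $Y=v=0$. We distinguish three regions.

\emph{Region 1: $|y|\le3K$.} Here $\rho\simeq\e$. By \eqref{eq:Xzeta} and \eqref{eq:expand}, on $M_i\cap\cN_a$,
\begin{equation}\label{eq:core}
\frac{X^i_\zeta-q_a}{\e_a}=y+\psi_a\bigl(e^{A_a}(y-t_ae_a)-y\bigr)+O(\e),\qquad\frac{u_0}{\e_a}=U+O(\e).
\end{equation}
Thus the $\zeta$-derivatives of $\cF$ are bounded in this region. The first one is given at $\zeta=0$ by (c), up to $O(\e)$. By \eqref{eq:kappa}, the contribution of this region to $\|\cF(0)\|$, including the fluxes, is $O(\e)$.

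\emph{Region 2: $|y|\ge3K$ and $\e_a|y|\le2r_1$.} Here $X_\zeta$ differs from $X_0$ by a rigid motion, so $\cP$ does not depend on $\zeta$. We use the coordinate $z=\e_ay$ and the functions $s=\e_aU$ and $s_0=-z\cdot e_a-\e_ab$. Both are harmonic in $z$, and
$$
\de_z^j(s-s_0)=O(\e^{N-1}\rho^{2-N-j}).
$$
By \eqref{eq:expand}, $X:=X^i_0=\Theta_a(z^\perp,s_0)$. The inverse of its pulled back metric is $G^{kl}=\delta^{kl}+O(\rho)$, and $\Delta_X=\Delta_z+O(\rho)\de_z^2+O(1)\de_z$. We have
$$
\cP_1(X,u_0)=-\omega'(1-s)\Delta_Xs+\omega''(1-s)|\nabla_Xs|^2+f(\omega(1-s)).
$$
The same expression with $s_0$ in place of $s$ vanishes, because $1-s_0=|X|$. Subtracting, and using $\Delta_z(s-s_0)=0$ and $\Delta_Xs_0=O(1)$, we get $\cP_1=O((\e/\rho)^{N-1})$. On $\de M$ we have $|\nabla_zs|=|\nabla_zs_0|=|\nabla_Xs_0|=1$. Therefore
$$
2\cP_2=(G^{kl}-\delta^{kl})(\de_ks\,\de_ls-\de_ks_0\,\de_ls_0)=O\bigl(\rho(\e/\rho)^{N-1}\bigr).
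$$
Since $\rho(\e/\rho)^{N-1}=\e^{3/4}\rho^{1/4}(\e/\rho)^{1+\gamma}$, this region contributes $O(\e^{3/4})$ to $\|\cF(0)\|$.

\emph{Region 3: the rest of $M$.} Here $\rho\simeq1$. Outside the necks $\cP(X_\zeta,u_0)=0$, and on $\cE_a$ we have $X^i_\zeta=e^{\chi_aA_a}x+O(\e^{N-1})$. The pair $(e^{\chi_aA_a}x,\omega(|x|))$ is an exact solution for every $\zeta$, because $|e^{\chi_aA_a}x|=|x|$. Hence $\cP(X_\zeta,u_0)$ and its $\zeta$-derivatives are $O(\e^{N-1})$. In the norm of $\cY$ this is $O(\e^{3/4})$.

This proves (i) and (c). Finally, the scaled version of $(X_0,u_0)$ differs from that of $(x,\omega)$ by $O((\e/\rho)^{N-1})$ in case (a). In case (b) it differs from that of $(\e_ay,\e_aU)$ by $O(\rho)$, and the term $rf(r\tilde u)$ is $O(\rho)$ as well. So (a) and (b) follow from \eqref{eq:scaled}.
\end{proof}

\section{Mapping properties of the linearization}\label{sec:linear}

We first solve the linear problems on a ball and on a neck. On $\ov B$ we define the norms $\|\cdot\|_{j,\beta}$ and $\|\cdot\|_*$ as above with $\rho=\dist(x,\Pi)$, where $\Pi\subset\de B$ is a nonempty set of points with mutual distances at least one. On $\ov\cC$ we define them with $\rho=\langle y\rangle$.

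\begin{Lemma}\label{lem:ball}
For every $\sigma\in C^{0,\alpha}(\ov B)\times C^{1,\alpha}(\de B)$ there is a unique $(w,\lambda)\in C^{2,\alpha}(\ov B)\times\R^N$ with
$$
\cJ_\omega w-(\lambda\cdot\bm,0)=\sigma,\qquad\int_Bw\,\bm=0 .
$$
It satisfies $\|w\|_{2,\gamma}+|\lambda|\le C\|\sigma\|_*$, with $C$ independent of $\Pi$.
\end{Lemma}

\begin{proof}
We claim that the kernel of $\cJ_\omega$ is spanned by $\de_1\omega,\dots,\de_N\omega$. Let $v(r)$ be the coefficient of a spherical harmonic of degree $l$ in an element of the kernel. The boundary condition reads $(v/\omega')'(1)=0$. For $l=0$, (H) gives $v=0$. For $l=1$, $v$ is a multiple of $\omega'$. For $l\ge2$, the quotient $z=v/\omega'$ solves
$$
\bigl(r^{N-1}\omega'^2z'\bigr)'=\bigl(l(l+N-2)-(N-1)\bigr)r^{N-3}\omega'^2z .
$$
We multiply by $z$ and integrate over $(0,1)$. There is no boundary term at $0$, since $\omega''(0)\neq0$. This gives $v=0$ and proves the claim.

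The problem is self-adjoint. It is therefore solvable if and only if
$$
\int_B(\sigma_1+\lambda\cdot\bm)\nabla\omega+\int_{\de B}\sigma_2\nabla\omega=0 .
$$
The matrix $\int_B\bm\otimes\nabla\omega$ is a negative multiple of the identity. This gives existence and uniqueness. It also gives $|\lambda|\le C\|\sigma\|_{L^1}\le C\|\sigma\|_*$, because $\gamma<N-2$.

Let $\vartheta$ be smooth with $|\vartheta|\le1$, and let $w_\vartheta$ be the solution for the data $(\vartheta,0)$. It is uniformly bounded by $W^{2,p}$ estimates. Green's formula yields
$$
\int_Bw\vartheta=\int_B(\sigma_1+\lambda\cdot\bm)w_\vartheta+\int_{\de B}\sigma_2w_\vartheta ,
$$
and so $\|w\|_{L^1}\le C\|\sigma\|_*$. By local estimates, $|w|\le C\|\sigma\|_*$ at any fixed distance from $\Pi$.

Near $e\in\Pi$ we have $\rho=|x-e|$, and we use the barrier $W=\rho^{-\gamma}-\delta(1-|x|)\rho^{-\gamma-1}$. Note that $-\Delta\rho^{-\gamma}=\gamma(N-2-\gamma)\rho^{-\gamma-2}$, and that $\de_\nu\rho^{-\gamma}=O(\rho^{-\gamma})$ on $\de B$. Hence, for a small $\delta>0$ and for $\rho$ below a small constant $r_2$, we have $W\simeq\rho^{-\gamma}$ and
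$$
-(\Delta+f'(\omega))W\ge c_1\rho^{-\gamma-2},\qquad(\de_\nu+\omega''(1))W\ge c_1\rho^{-\gamma-1}
$$
with $c_1>0$. The quotient $w/W$ tends to zero at $e$. By these inequalities, a maximum of $\pm w/W$ on $\{\rho\le r_2\}$ which exceeds $C\|\sigma\|_*$ can lie neither in $B$ nor on $\de B$, unless $\rho=r_2$. Thus $|w|\le C\|\sigma\|_*\rho^{-\gamma}$, and the scaled Schauder estimates finish the proof.
\end{proof}

On the neck we keep the notation $a,\bar a$ for the two orientations of the axis. The cutoffs $\psi_a,\psi_{\bar a}$ are now defined on all of $\ov\cC$. Let $\cL$ be the linearization of $(\cP^0,\Phi^0(S_a))$ at $(\id,U)$, and put
$$
\widehat\cL(w,\zeta_a,\zeta_{\bar a}):=\cL\bigl[\iota_Uw+(\psi_aZ_a+\psi_{\bar a}Z_{\bar a},0)\bigr].
$$
Since $Z_a$ is a Killing field, $\cL[\psi_aZ_a,0]$ is supported in $\{2K\le|y|\le3K\}$.

\begin{Lemma}\label{lem:neck}
There is a linear map $(\sigma,\phi)\mapsto(w,\zeta_a,\zeta_{\bar a})$, defined for $\|\sigma\|_*<\infty$ and $\phi\in\R^N$, such that
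$$
\widehat\cL(w,\zeta_a,\zeta_{\bar a})=(\sigma,\phi),\qquad\|w\|_{2,\gamma}+|\zeta_a|+|\zeta_{\bar a}|\le C(\|\sigma\|_*+|\phi|).
$$
It commutes with the orthogonal maps which preserve $\cC$.
\end{Lemma}

\begin{proof}
We may take $e_a=e_N$.

\emph{Step 1: the range of $\cJ_U$.} Let $W$ be a positive smooth function on $\ov\cC$ which equals $|y|^{-\gamma}-\delta|y_N||y|^{-\gamma-1}$ for large $|y|$, where $\delta>0$ is small. At infinity, $y_N$ is bounded on $\de\cC$ and $\nu=\mp e_N+O(|y|^{1-N})$. Hence there are a smooth compactly supported function $V\ge0$ and $c_1>0$ with
$$
(-\Delta+V)W\ge c_1\langle y\rangle^{-\gamma-2}\quad\text{in }\cC,\qquad(\de_\nu+V)W\ge c_1\langle y\rangle^{-\gamma-1}\quad\text{on }\de\cC .
$$
The operator $\cJ^V=(\Delta-V,-\de_\nu-V)$ is injective on functions tending to zero, by the maximum principle. It is an isomorphism from $\{\|w\|_{2,\gamma}<\infty\}$ onto $\{\|\sigma\|_*<\infty\}$. Indeed, we can solve on $\cC\cap\{|y|<n\}$ with zero Dirichlet data on the sphere, compare with multiples of $W$, let $n\to\infty$, and apply the Schauder estimates. Since $U_{\nu\nu}=O(|y|^{-N})$, the difference $\cJ_U-\cJ^V$ is compact. So $\cJ_U$ is Fredholm of index zero.

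The same argument works for every exponent $\gamma'\in(0,N-2)$ in place of $\gamma$. If $\cJ_Uw=0$ and $\|w\|_{2,\gamma}<\infty$, then $\cJ^Vw$ belongs to the target space for each such $\gamma'$. Hence $\|w\|_{2,\gamma'}<\infty$. Taking $\gamma'>(N-2)/2$ gives $\nabla w\in L^2$. By Proposition~\ref{prop:neck}(iii), the kernel of $\cJ_U$ is thus spanned by $\de_1U,\dots,\de_{N-1}U$, and the range has codimension $N-1$. By Green's formula, the range is annihilated by the surjective map
$$
\Xi(\sigma):=\int_\cC\sigma_1\nabla_{y'}U+\int_{\de\cC}\sigma_2\nabla_{y'}U\ \in\R^{N-1}.
$$
It therefore equals $\ker\Xi$.

\emph{Step 2: tilting one end.} Let $\sigma=D\cP^0(\id,U)[\psi_aA_ay,0]$. We apply \eqref{eq:flux} to the region between the waist and the cross-section $\{|y|=4K,\ y\cdot e_a<0\}$, and we differentiate along this variation. The flux through the waist does not change. The outward flux $-\kappa e_a$ through the other cross-section is rotated, so its derivative is $-\kappa\theta_a$. Since $\nu=-\nabla U$, we obtain $\Xi(\sigma)=\kappa\theta_a$. Together with Step 1, this shows that the first component of $\widehat\cL$ is surjective.

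\emph{Step 3: adjusting the flux.} We use Lemma~\ref{lem:flux}(ii) twice. First let $\theta_{\bar a}=-\theta_a$ and $t_a=t_{\bar a}=0$, so that $A_{\bar a}=A_a$, and let
$$
w=-(1-\psi_a-\psi_{\bar a})\,A_ay\cdot\nabla U .
$$
This function has compact support. The total variation is equivalent to the infinitesimal rotation $(A_ay,0)$. Hence $\widehat\cL(w,\zeta_a,\zeta_{\bar a})=(0,\kappa\theta_a)$.

Next let $\theta_a=\theta_{\bar a}=0$ and $t_a=t_{\bar a}=b$, and let
$$
w=U-y\cdot\nabla U+(\psi_aZ_a+\psi_{\bar a}Z_{\bar a})\cdot\nabla U .
$$
At infinity the constants $-b$ and $b$ cancel, so $\|w\|_{2,N-2}<\infty$ by Proposition~\ref{prop:neck}(ii). The total variation is equivalent to the infinitesimal dilation $(y,U)$. Hence $\widehat\cL(w,\zeta_a,\zeta_{\bar a})=(0,(N-1)\kappa e_a)$.

Thus $\widehat\cL$ is surjective with finite dimensional kernel, and it has a bounded right inverse. Averaging this over the compact symmetry group of $\cC$ makes it equivariant.
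\end{proof}

We now patch these solution operators together. On $\cN_a$ let
$$
\eta_l:=\eta\Bigl(5\,\frac{\log\rho}{\log\e_a}+2-l\Bigr),\qquad l=1,2,3,
$$
and put $\eta_l=0$ outside the necks. Then $\eta_l=0$ where $\rho\ge\e_a^{l/5}$, and $\eta_l=1$ where $\rho\le\e_a^{(l+1)/5}$. In the scaled charts, all derivatives of $\eta_l$ are $O(1/|\log\e|)$.

Let $(\sigma,\phi)\in\cY$. For each vertex $i$, apply Lemma~\ref{lem:ball} to $(1-\eta_2)\sigma|_{M_i}$, extended by zero to $\ov B$, and call the result $(w_i,\lambda_i)$. For each edge, apply Lemma~\ref{lem:neck} to $\bigl((\e_a\eta_2\sigma_1,\eta_2\sigma_2),\e_a^{1-N}\phi_a\bigr)$ on $\cN_a$, extended by zero to $\ov\cC$, and call the result $(w_a,\zeta_a,\zeta_{\bar a})$. We define $\cR(\sigma,\phi):=(Y,v,\zeta,\lambda)$, where
$$
(Y,v):=\sum_{\text{vertices}}(1-\eta_3)\,\iota_\omega w_i+\sum_{\text{edges}}\eta_1\,\e_a\,\iota_Uw_a
$$
and each term lives on its own ball or neck.

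\begin{Proposition}\label{prop:R}
The operator $\cR:\cY\to\cX$ satisfies $\|\cR\|\le C$ and $\|D\cF(0)\cR-\id\|\le C/|\log\e|$.
\end{Proposition}

\begin{proof}
The first bound follows from the two lemmas and (G1), with $\Pi$ the set of directions $e_a$ at the vertex. Note that at most two terms of the sum are nonzero at any point.

Let $(\sigma,\phi)$ have norm one. By Proposition~\ref{prop:F}(ii), we may replace $D\cF(0)$ by the model operators, at the cost of $O(\e^{1/5})$. Commuting these with $1-\eta_3$ and $\eta_1$ costs $O(1/|\log\e|)$. The ball terms then give $(1-\eta_3)(1-\eta_2)\sigma=(1-\eta_2)\sigma$ and no flux. Since $\eta_1=1$ on $\{|y|\le3K\}$, the neck terms give $\eta_1\eta_2\sigma=\eta_2\sigma$ and the fluxes $\phi_a$. The sum is $(\sigma,\phi)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first solve the problem on $M$ for an arbitrary loaded graph.

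\begin{Proposition}\label{prop:local}
For small $\e$, one can assign to every loaded graph an element $(Y,v,\zeta,0)\in\cX$ of norm at most $C\e^{3/4}$ such that the pair $(X,u)=(X_\zeta+Y,u_0+v)$ satisfies
$$
\cP(X,u)=0,\qquad u>0\ \text{ in }M\setminus\de M,\qquad\Phi(S_a)=\kappa\e_a^{N-1}e_a .
$$
It depends only on the data $(e_a,\e_a)$, and it has the following properties.
\begin{itemize}
\item[(i)] The vectors \eqref{eq:da} satisfy $d_a=(2+2b\e_a)e_a+r_a$ with $|r_a|\le C\e^{3/4}$ and $|r_a\cdot e_a|\le C\e^{3/2}$.
\item[(ii)] The assignment commutes with isomorphisms of loaded graphs and with orthogonal maps of $\R^N$.
\item[(iii)] Suppose that two loaded graphs coincide within distance $n$ of a vertex $i$. Then their functions $(Y,v)$ on $M_i$, and their parameters $\zeta_a,\zeta_{\bar a}$ on the edges at $i$, differ by at most $C\e^{3/4}2^{-n}$ in norm.
\item[(iv)] For a fixed underlying graph, each $d_a$ depends continuously on the data.
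\end{itemize}
\end{Proposition}

\begin{proof}
Consider $\cT(\sy):=\sy-\cF(\cR\sy)$ on $\cY$. By Propositions~\ref{prop:F} and~\ref{prop:R}, we have $\|\cT(0)\|\le C\e^{3/4}$, and $\|D\cT\|\le1/2$ on a ball of fixed radius. So the iterates $\sy_n=\cT^n(0)$ converge to a fixed point $\sy_\infty$, with
\begin{equation}\label{eq:iterates}
\|\sy_n-\sy_\infty\|\le C\e^{3/4}2^{-n}\qquad\text{for }n\ge0 .
\end{equation}
Put $(Y,v,\zeta,\lambda):=\cR\sy_\infty$. This is a zero of $\cF$ of norm at most $C\e^{3/4}$. The auxiliary number $\e$ enters only through the norms, so the result does not depend on it.

We apply \eqref{eq:flux} to $M_i$. By (G3),
$$
0=\kappa\sum_a\e_a^{N-1}e_a=-\int_{M_i}(\lambda_i\cdot\bm)\nabla_Xu .
$$
The matrix acting on $\lambda_i$ is $\int_B\bm\otimes\nabla\omega+o(1)$ as $\e\to0$, and so it is invertible. Hence $\lambda_i=0$ and $\cP(X,u)=0$.

In every scaled chart, $u_0/\rho(P)$ is bounded below by a fixed multiple of the distance to $\de M$, truncated at one. On the other hand, $v/\rho(P)$ vanishes on $\de M$ and is $O(\e^{3/4})$ in $C^1$. Thus $u>0$ in the interior.

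Part (i) follows from the definition of $q_a$, from $|\zeta|\le C\e^{3/4}$, and from $e^{A_a}e_a\cdot e_a=\cos|\theta_a|$. Part (ii) holds because every step of the construction is equivariant.

For (iii), call $\sigma|_{M_i}$ and the $\phi_a$ with $a$ leaving $i$ the part of $\sy=(\sigma,\phi)$ at $i$. The parts of $\cR\sy$ and $\cT(\sy)$ at $i$ are determined by the parts of $\sy$ at $i$ and its neighbours, and by the data on the edges at these vertices. Hence the part of $\cR\sy_n$ at $i$ only depends on the loaded graph within distance $n+3$ of $i$. Now (iii) follows from \eqref{eq:iterates}.

For (iv), note that the iterates are smooth functions. The part of $\cR\sy_n$ at $i$ is obtained from finitely many of the data by finitely many operations. These are smooth changes of variables, multiplication by cutoffs, evaluation of $\cP$ and $\Phi$, and application of the two fixed solution operators of Section~\ref{sec:linear} to smooth compactly supported data. Each operation is continuous for local $C^\infty$ convergence. So the parameters $\zeta_a$ in $\cR\sy_n$ depend continuously on the data, and they converge uniformly by \eqref{eq:iterates}.
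\end{proof}

\begin{Lemma}\label{lem:embed}
Let $\delta>0$, and let $\e$ be small depending on $\delta$. Suppose that there are points $p_i\in\R^N$ such that
\begin{align}
p_j-p_i&=d_a&&\text{for every edge }a=(i,j),\label{eq:closing}\\
|p_j-p_i|&\ge2+\delta&&\text{for all distinct nonadjacent vertices }i,j.\label{eq:separated}
\end{align}
Then the map $X$ which equals $p_i+X^i_\zeta+Y$ on $M_i$ is a proper embedding of $M$. The domain $\Omega=X(M\setminus\de M)$ is smooth, and $u\circ X^{-1}$ is a bounded solution of \eqref{eq:main} in $\Omega$.
\end{Lemma}

\begin{proof}
By \eqref{eq:closing}, $X$ is a well defined immersion. We fix a large $K_1$, and we let $O_i\subset M_i$ be the set of $x\in\ov B$ with $|x-e_a|\ge K_1\e$ for all $a$ leaving $i$. Let $Q_a$ be the closure of the component of $M\setminus\bigcup O_i$ which contains $S_a$.

On $O_i$ we have $|Y|\le C\e^{7/4}$, and \eqref{eq:Xzeta} gives
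$$
|X-p_i|\le1+C\e K_1^{2-N}+C\e^{7/4},\qquad|D_xX-I|\le CK_1^{1-N}+C\e^{3/4}.
$$
Two points $x,x'\in O_i$ are joined in $O_i$ by a path of length at most $\frac\pi2|x-x'|$. So, for $K_1$ large and then $\e$ small,
\begin{equation}\label{eq:bilip}
|X(x)-X(x')|\ge\tfrac12|x-x'|\quad\text{and}\quad|X(x)-p_i|\le1+\frac{b\e}{2C_0}\qquad\text{on }O_i .
\end{equation}
By Proposition~\ref{prop:local}(i) and \eqref{eq:separated}, any two centers are more than $2+b\e/C_0$ apart. Hence $X$ is injective on $\bigcup O_i$.

Now let $X(P)=X(P')$ with $P\in Q_a$ and $a=(i,j)$. Put $n_a=p_i+q_a=p_j+q_{\bar a}$. By \eqref{eq:core} and \eqref{eq:expand}, the map $(X-n_a)/\e_a$ converges in $C^1$ to the identity on bounded subsets of $\ov\cC$ as $\e\to0$. In particular, $|X(P)-n_a|\le CK_1\e$, and $X(M_l)$ lies within distance $1+CK_1\e$ of $p_l$ for every $l$.

The point $n_a$ is within $o(1)$ of the midpoint of $p_i$ and $p_j$. Its distance to every other center is therefore at least $\sqrt3-o(1)$. So $P'\in M_i\cup M_j$, say $P'\in M_i$. By (G2), $P'$ lies in no set $Q_{a'}$ other than $Q_a$. If $P'\in O_i$, we compare it with a point of $O_i\cap Q_a$ by means of \eqref{eq:bilip}, and we find $|x(P')-e_a|\le CK_1\e$. In all cases, both $P$ and $P'$ lie in $\{|y|\le CK_1\}\subset\cN_a$. On this set $X$ is injective for small $\e$, and so $P=P'$.

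The map $X$ is proper because the centers are separated. The domain and the solution are of class $C^{2,\alpha}$, hence smooth by \cite{KN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} (completed)]
\emph{Step 1: the Delaunay domains.} Let $\cG=\Z$, with $e_a=e$ and $\e_a=\tau$ for all edges $a=(i,i+1)$. By Proposition~\ref{prop:local}(ii), the solution is invariant under the shift and under the orthogonal maps fixing $e$. Hence $d_a=\ell_\tau e$ for all these edges, with $\ell_\tau=2+O(\tau)$. Lemma~\ref{lem:embed}, applied with $p_i=i\ell_\tau e$, yields a Delaunay domain $\cD_\tau$. Its flux is $\kappa\tau^{N-1}e$, and it converges to a chain of tangent unit balls as $\tau\to0$.

\emph{Step 2: a family of loaded graphs.} Let $\Gamma$ be admissible, and put $\e=L^{-1/2}$. From now on, constants may depend on $\Gamma$. Choose a finite set $\cB$ of representatives of the bounded edges modulo $\Lambda$. Orient each $E\in\cB$ from an endpoint $E^-$ to an endpoint $E^+$, and put
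$$
V_E=E^+-E^-,\qquad e^0_E=V_E/|V_E|,\qquad F^0_E=\mu_Ee^0_E .
$$
All quantities indexed by $\cB$ are extended periodically. Consider the finite dimensional space
$$
\cZ:=\Bigl\{\xi\in(\R^N)^{\cB}:\ \sum_{E^-=P}\xi_E=\sum_{E^+=P}\xi_E\ \text{ at every vertex }P\Bigr\}.
$$
Its orthogonal complement consists of the families $(\pi(E^+)-\pi(E^-))_E$, where $\pi$ is a $\Lambda$-periodic $\R^N$-valued function on the vertices. For $F\in\R^N\setminus\{0\}$ let
$$
H(F):=\bigl(2+2b\e|F|^{1/(N-1)}\bigr)\frac F{|F|}.
$$
Choose integers $n_E\simeq L$ with $|n_EH(F^0_E)-LV_E|\le3$. Let $\cG$ be obtained from $\Gamma$ by dividing each bounded edge $E$ into $n_E$ edges, and each ray into infinitely many.

For small $\xi\in\cZ$ put $F_E=F^0_E+\xi_E$ on the bounded edges. On a ray $E$ starting at $P$ put $F_E=\mu_Ee_{P,E}$. We give every edge $a\subset E$, oriented like $E$, the data
$$
e_a=e_E:=F_E/|F_E|,\qquad\e_a=\e|F_E|^{1/(N-1)} .
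$$
Then (G1) and (G2) hold by admissibility, and (G3) holds by \eqref{eq:balance} and the definition of $\cZ$. So Proposition~\ref{prop:local} applies, and its solution is $\Lambda$-invariant. For $E\in\cB$, the total displacement
$$
d_E(\xi):=\sum_{a\subset E}d_a=n_EH(F_E)+\sum_{a\subset E}r_a
$$
is a continuous function of $\xi$.

\emph{Step 3: closing the cycles.} We have
$$
(e_E-e^0_E)\cdot\xi_E=\tfrac12\bigl(|F_E|+|F^0_E|\bigr)|e_E-e^0_E|^2 .
$$
Moreover, $|F|^{1/(N-1)}F/|F|$ is the gradient of a multiple of $|F|^{N/(N-1)}$, which is uniformly convex near $F^0_E$. Since $b>0$, it follows that
$$
\bigl(H(F_E)-H(F^0_E)\bigr)\cdot\xi_E\ge c_1|e_E-e^0_E|^2+c_1\e|\xi_E|^2
$$
for some $c_1>0$. Writing $\xi_E=(|F_E|-|F^0_E|)e_E+|F^0_E|(e_E-e^0_E)$ and using Proposition~\ref{prop:local}(i), we also get
$$
|r_a\cdot\xi_E|\le C\e^{3/2}+C\e^{3/4}|e_E-e^0_E|\le C\e^{3/2}+c_1|e_E-e^0_E|^2 .
$$
Since $n_E\simeq L=\e^{-2}$, the rounding error in the choice of $n_E$ is negligible, and
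$$
\sum_{E\in\cB}\bigl(d_E(\xi)-LV_E\bigr)\cdot\xi_E\ge L\bigl(c_2\e|\xi|^2-C\e^{3/2}\bigr)
$$
with $c_2>0$. The right hand side is positive on the sphere $|\xi|=C_1\e^{1/4}$ for a suitable constant $C_1$. By Brouwer's theorem, there is $\xi\in\cZ$ with $|\xi|\le C_1\e^{1/4}$ such that $(d_E(\xi)-LV_E)_E$ is orthogonal to $\cZ$. If $\cZ=\{0\}$, we simply take $\xi=0$.

We fix this $\xi$. Then $d_E-LV_E=\pi(E^+)-\pi(E^-)$ for a periodic function $\pi$. The left hand side is $O(L\e^{1/4})$, and $\Gamma$ is connected. So we may assume that $|\pi|\le CL\e^{1/4}$. Put $p_P=LP+\pi(P)$ at the vertices of $\Gamma$, and define the remaining $p_i$ by adding the vectors $d_a$ along the edges and rays. Then \eqref{eq:closing} holds, and the configuration is $L\Lambda$-periodic.

\emph{Step 4: embeddedness.} Denote by $p_{P,E,n}$ the $n$-th center along $E$, counted from the vertex $P$. We have
\begin{equation}\label{eq:centers}
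p_{P,E,n}=p_P+2n\,e_{P,E}+O(n\e^{1/4}),
\end{equation}
because each step equals $2e_{P,E}+O(\e^{1/4})$. Let $E$ be a ray, and let $\tau=\e\mu_E^{1/(N-1)}$. Within distance $n-1$ of the $n$-th vertex of $E$, our loaded graph coincides with that of Step 1. By Proposition~\ref{prop:local}(iii), the $n$-th step along $E$ equals $\ell_\tau e_{P,E}+O(\e^{3/4}2^{-n})$. Hence there is a point $p_E=p_P+O(\e^{3/4})$ such that
\begin{equation}\label{eq:ray}
p_{P,E,n}=p_E+n\ell_\tau e_{P,E}+O(\e^{3/4}2^{-n}).
\end{equation}
By \eqref{eq:centers} and \eqref{eq:ray}, for every edge or ray $E$, the set of centers along $E$ has Hausdorff distance at most $CL\e^{1/4}$ from $LE$.

We now verify \eqref{eq:separated}. Nonadjacent centers on the same edge are at least $3$ apart. Centers on disjoint edges are separated by a fixed multiple of $L$. Finally, let $E\ne E'$ have a common vertex $P$. By admissibility, $e_{P,E}\cdot e_{P,E'}\le\frac12-\delta$ for a fixed $\delta\in(0,\frac12)$. For $n,n'\ge1$ this gives
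$$
|2ne_{P,E}-2n'e_{P,E'}|^2\ge(2+4\delta)(n^2+n'^2)\ge(1+2\delta)(n+n')^2 .
$$
By \eqref{eq:centers}, the two centers are at least $(\sqrt{1+2\delta}-C\e^{1/4})(n+n')\ge2+\delta$ apart for large $L$. So Lemma~\ref{lem:embed} yields a smooth domain $\Omega_L$ with a bounded solution of \eqref{eq:main}.

\emph{Step 5: conclusion.} Part (i) follows from Steps 3 and 4, since $\e^{1/4}=L^{-1/8}$.

The manifold $M$ is a union of topological balls $M_i$, which meet in discs according to $\cG$. Since $N\ge3$, the hypersurface $\de\cC$ is connected, and so is a sphere with finitely many small discs removed. Hence $\de M$ is connected. The closed connected hypersurface $\de\Omega_L$ divides $\R^N$ into exactly two components. This proves (ii).

For (iii), let $(X_\tau,u_\tau)$ be the pair of Step 1 with $e=e_{P,E}$, translated by $p_E$. Along the ray $E$, the two model manifolds coincide. By Proposition~\ref{prop:local}(iii) and \eqref{eq:ray}, the differences $X-X_\tau$ and $u-u_\tau$ are $O(2^{-n})$ in $C^{2,\alpha}$ on the $n$-th piece, with a constant depending on $L$. So $\Psi=X\circ X_\tau^{-1}$ has the required properties.
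\end{proof}

\section{Domains with prescribed topology}\label{sec:top}

By Theorem~\ref{thm:main}, Corollary~\ref{cor:top} reduces to finding suitable admissible networks.

\begin{proof}[Proof of Corollary~\ref{cor:top}]
(i) For $k=3$ we take three coplanar rays with equal weights, meeting at angles $2\pi/3$.

Let $k=4$ and $g\ge0$. Choose a positive, convex, piecewise linear function $\varphi$ on $\R$ with $|\varphi'|<1/2$ and with corners exactly at $0,1,\dots,g$. In a plane of $\R^N$, let $\Gamma$ consist of the graphs of $\varphi$ and $-\varphi$ and of the $g+1$ vertical segments joining their corners. Give the edges of the graphs the weight $(1+\varphi'^2)^{1/2}$, and give each vertical segment the jump of $\varphi'$ as its weight. At an upper vertex, with slopes $\varphi'_-$ and $\varphi'_+$ on its two sides, the forces are
$$
(1,\varphi'_+),\qquad(-1,-\varphi'_-),\qquad(0,\varphi'_--\varphi'_+).
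$$
They add up to zero, and the lower vertices are symmetric. Since $\arctan\frac12<\frac\pi6$, all angles exceed $\pi/3$. This network is admissible, and it has four rays and first Betti number $g$.

To increase $k$ by one, choose an interior point $P$ of a ray with direction $e$ and weight $\mu$. Replace the part of the ray beyond $P$ by two rays of weight $\mu$ with the directions $\frac12e\pm\frac{\sqrt3}2e'$, where $e'$ is a unit vector orthogonal to $e$. The new vertex is balanced and has angles $2\pi/3$. Every other edge lies in a two-dimensional plane through $P$, and such a plane contains at most two unit vectors which form the angle $\pi/3$ with $e$. As $N\ge3$, we can choose $e'$ so that the new rays miss all other edges. The new network is admissible and has the same Betti number.

For $N=3$, the boundary of $\Omega_L$ consists of spheres joined by tubes along this graph. It therefore has genus $g$ and $k$ punctures.

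(ii) Let $m\ge2$ be the rank of $\Lambda$. The directions of the elements of $\Lambda$ are dense in the unit sphere of its span. So there are linearly independent $v_1,\dots,v_m\in\Lambda$ whose mutual angles lie in $(\pi/3,2\pi/3)$. For a suitable integer $n$, the lattice $\Lambda'=\frac1n(\Z v_1+\dots+\Z v_m)$ contains $\Lambda$. Let $\Gamma$ be the union of the lines with directions $v_1,\dots,v_m$ through the points of $\Lambda'$, with all weights equal to one. This is an affine image of the cubic grid in $\R^m$. It is an admissible network with periods $\Lambda$ and without rays. It has one end and an infinitely generated fundamental group, and so does $\Omega_L$.
\end{proof}

\end{document}
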